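# QUANTUM ERGODICITY OF BOUNDARY VALUES OF EIGENFUNCTIONS ON LIPSCHITZ DOMAINS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The billiard flow of a Lipschitz domain in a Riemannian manifold is defined almost everywhere. We prove that if it is ergodic, then the Dirichlet, Neumann and Robin eigenfunctions and their boundary values equidistribute. Earlier theorems required a piecewise smooth boundary, or a convex $C^{1,1}$ one. For Dirichlet conditions, equidistribution holds in every frequency window $[\lambda,\lambda+1]$. For Neumann boundary values it holds in the windows $[\lambda,2\lambda]$, and can fail in windows of any prescribed length $o(\lambda)$.

RÉSUMÉ. Sur tout domaine lipschitzien dont le billard est ergodique, les fonctions propres et leurs valeurs au bord s'équidistribuent. Pour le problème de Dirichlet, ceci vaut dans chaque fenêtre spectrale de longueur un. Pour le problème de Neumann, aucune longueur $o(\lambda)$ ne convient en général.

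## 1. INTRODUCTION

This paper removes the smoothness assumptions from the quantum ergodicity theorem for boundary values, and examines how short the spectral windows in that theorem can be.

Let $M$ be a connected open subset of a closed smooth Riemannian manifold $(\widetilde M,g)$ of dimension $d\ge2$. We assume only that its boundary $\Gamma$ is nonempty and Lipschitz. Let $n$ be the inward unit normal. Let $(e_j)$ be an orthonormal basis of eigenfunctions, $-\Delta e_j=\lambda_j^2e_j$, for one of the boundary conditions below. Put $h_j=\lambda_j^{-1}$, and let $w_j$ be the extension of $e_j$ by zero.

For $\varrho=(x,\eta)\in T^*\Gamma$ write $\mathcal H=\{|\eta|<1\}$ and $\gamma=\sqrt{1-|\eta|^2}$. Denote by $d\varrho$ the symplectic measure, and by $dL$ the unnormalized Liouville measure on $S^*\widetilde M$.

| Condition | boundary value $b_j$ | $p(\varrho)$ | $j\in I(\lambda)$ means | $Z$ |
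|---|---|---|---|---|
| Dirichlet | $h_j\partial_ne_j$ | $4\gamma$ | $\lambda\le\lambda_j\le\lambda+1$ | $\lambda^{d-1}$ |
| Neumann | $e_j\vert_\Gamma$ | $4/\gamma$ | $\lambda\le\lambda_j\le2\lambda$ | $\lambda^d$ |
| Robin, $\partial_ne=Ke$ | $e_j\vert_\Gamma$ | $4\gamma/(\gamma^2+k^2)$ | $\lambda\le\lambda_j\le2\lambda$ | $\lambda^d$ |

Here $K$ is a first order operator with symbol $k\ge0$. Section 2 defines these operators, the billiard flow, and the boundary observables, which are semiclassical pseudodifferential operators with bounded measurable cutoffs.

**Theorem 1.** *Assume that the billiard flow of the Lipschitz domain $M$ is ergodic. Then for every boundary observable $A_h$,*
$$\lim_{\lambda\to\infty}\frac1Z\sum_{j\in I(\lambda)}\Big|\langle A_{h_j}b_j,b_j\rangle_{L^2(\Gamma)}-\frac1{L(S^*M)}\int_{\mathcal H}\operatorname{sym}(A)\,p\,d\varrho\Big|=0.\tag{1.1}$$
*Moreover, for every $a\in C_c^\infty(T^*\widetilde M)$,*
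$$\lim_{\lambda\to\infty}\frac1Z\sum_{j\in I(\lambda)}\Big|\langle \operatorname{Op}_{h_j}(a)w_j,w_j\rangle-\frac1{L(S^*M)}\int_{S^*M}a\,dL\Big|=0.\tag{1.2}$$

Chebyshev's inequality and a diagonal argument give a set $S$ with $\#(I(\lambda)\setminus S)=o(Z)$ along which the terms tend to zero, for any given countable family of observables. Taking a dense family together with the identity, one obtains a set of density one that serves for all pseudodifferential operators in a fixed atlas. In the Dirichlet case, only $o(\lambda^{d-1})$ indices are discarded in *each* unit window. Every window of a sufficiently large fixed length contains $\asymp\lambda^{d-1}$ eigenvalues (Proposition 3.2).

It is natural to ask for unit windows under all boundary conditions. That statement is false, and no length $o(\lambda)$ can replace the length $\lambda$ in the second line of the table.

**Theorem 2.** *Let $1\le W(\lambda)=o(\lambda)$. There is a Lipschitz domain in $\mathbb R^2$ with ergodic billiard flow whose Neumann eigenfunctions satisfy*
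$$\limsup_{\lambda\to\infty}\ \frac{\sum_{|\lambda_j-\lambda|\le W(\lambda)}\|b_j\|^2_{L^2(\Gamma)}}{\lambda W(\lambda)+\#\{j:|\lambda_j-\lambda|\le W(\lambda)\}}=\infty .$$

Quantum ergodicity is due to Shnirelman, Zelditch and Colin de Verdière; see the survey [No]. Gérard and Leichtnam [GL] proved it for Dirichlet eigenfunctions of convex $C^{1,1}$ domains and for their normal derivatives. Zelditch and Zworski [ZZ] treated the interior problem with a piecewise smooth boundary. For such boundaries, the result on boundary values was obtained by Hassell and Zelditch [HZ] in Euclidean space and by Burq [Bu] on manifolds. The boundary theorems of [GL, HZ, Bu] average over all $\lambda_j\le\lambda$. Unit windows are known on manifolds without boundary [HMR, DG].

We know of no earlier result, even in the interior, for general $C^1$ domains or general convex domains. Ergodic examples are plentiful there: a Baire typical $C^1$ convex planar table is ergodic [Tr].

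The proof in [Bu] deduces the boundary result from [ZZ], whose proof uses Egorov's theorem along reflected rays. That theorem is unavailable here. Instead we average over arbitrary sets of indices. The limit measures are then absolutely continuous, so the law of reflection is needed only at almost every boundary point, where $\Gamma$ is flat at the scale of the wavelength.

Several ingredients come from earlier work:

- The final convexity argument goes back to Zelditch [Ze], and the commutator identity of Section 4 to [GL, Bu].
- Absolutely continuous mixed states were used for rough potentials in [AFFGP].
- Almost everywhere flatness underlies the spectral asymptotics on Lipschitz domains in [Br, FL].
- The estimate (3.2) is the quasi-orthogonality of Barnett and Hassell [BH].
- The kernel computation of Section 3.2 is related to those in [TZ, DZ].

Section 2 reduces Theorem 1 to a statement that does not involve ergodicity. Section 3 proves that statement for Dirichlet conditions, and Section 4 for Robin and Neumann conditions. Section 5 proves Theorem 2.

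**Remark 1.1.** The exceptional set cannot be removed, because of Hassell's stadia [Ha]. We do not obtain a rate of convergence in (1.1).

## 2. ASSUMPTIONS AND LIMIT MEASURES

A *chart* is a smooth coordinate cylinder in which $M=\{x_d>\varphi(x')\}$ with $\varphi$ Lipschitz. We use $x'$ as a coordinate on $\Gamma$. The surface measure is $d\sigma=\kappa\,dx'$, with $\kappa^{\pm1}\in L^\infty$. A *boundary observable* is a finite sum of operators
$$A_h=\theta_1\,a(x',hD_{x'})\,\theta_2,\qquad \operatorname{sym}(A)=\theta_1\theta_2a,$$
where $\theta_1,\theta_2\in L^\infty(\Gamma)$ are compactly supported in a chart, and $a$ is bounded with all its derivatives.

We fix finitely many charts, including those used by $A$. In each we fix a cutoff equal to $1$ on a slightly smaller cylinder. The smaller cylinders cover $\Gamma$ and contain the supports of the $\theta_i$. Local statements refer to them, and the cutoff is omitted from the notation.

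For functions $\psi$ on $\mathbb R^d\simeq T_x\widetilde M$ and $\vartheta$ on $\mathbb R^{d-1}\simeq T_x\Gamma$, put
$$\psi_{x,h}(z)=\psi\big((z-x)/h\big),\qquad \vartheta_{x,h}(z)=\vartheta\big((z'-x')/h\big)\quad(z\in\Gamma).$$

The Robin operator $K:H^1(\Gamma)\to L^2(\Gamma)$ is assumed bounded and symmetric, with $\langle Ku,u\rangle\ge-C\|u\|^2_{L^2}$. By duality and interpolation it defines a bounded form on $H^{1/2}(\Gamma)$. The Laplacian is associated with the form $\|\nabla u\|^2+\langle Ku,u\rangle$ on $H^1(M)$.

We also assume that $K$ has a *symbol* $k(x,\eta)$. This is a measurable function, homogeneous of degree one and smooth in $\eta\neq0$, with $0\le k\le C|\eta|$. In each chart, for almost every $x$ and all $v\in C_c^\infty(\mathbb R^d)$, it must satisfy
$$\big\|hK(v_{x,h}|_\Gamma)-\big(k(x,D)(v|_{T_x\Gamma})\big)_{x,h}\big\|_{L^2(\Gamma)}=o(h^{(d-1)/2}).\tag{2.1}$$

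These assumptions hold for self-adjoint classical first order pseudodifferential operators with nonnegative principal symbol, on a smooth boundary or supported in the smooth part of the boundary, as in [HZ, Bu]. One may add any bounded self-adjoint operator on $L^2(\Gamma)$, such as a real $L^\infty$ coefficient of either sign. The Neumann condition is the case $K=0$.

### 2.1. The billiard flow

Let $G^t$ be the Hamiltonian flow of $|\xi|^2/2$, and $H$ its generator. For $\varrho\in\mathcal H$ put $\varrho^\pm=(x,\eta\pm\gamma n)$. The map $(t,x,\xi)\mapsto G^t(x,\xi)$ on $\mathbb R\times S^*\widetilde M|_\Gamma$ is locally Lipschitz, with Jacobian $|\xi\cdot n|$. On each hemisphere, the spherical measure $d\omega$ satisfies $|\xi\cdot n|\,d\omega=d\eta$.

By the area formula, almost every geodesic therefore meets $\Gamma$ only transversally, and only at points where $\Gamma$ is differentiable. Each such meeting is an isolated crossing between $M$ and its exterior. Furthermore, $dL=dt\,d\varrho$ in the parametrizations $G^t\varrho^\pm$.

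Let $\tau(\varrho)$ be the first return time of $G^t\varrho^+$ to $\Gamma$. Then $\int\tau\,d\varrho\le L(S^*M)$, so $\tau$ is finite almost everywhere. Define $\beta$ by $G^{\tau(\varrho)}\varrho^+=\beta(\varrho)^-$. Computing the measure of a union of chords from either end shows that $\beta$ preserves $d\varrho$. By Poincaré recurrence, $\sum_l\tau(\beta^l\varrho)=\infty$ almost everywhere.

The billiard flow $\Phi^t$ is the suspension of $\beta$ with roof $\tau$, completed by $G^t$ on the geodesics that never meet $\Gamma$. It preserves $L$.

If a function $f$ is constant along chords, let $f^+(\varrho)$ be its value on the chord leaving $\varrho$, and $f^-(\varrho)$ its value on the chord arriving there. When $f$ is $\Phi^t$-invariant, these agree and we write $f(\varrho)$. If moreover $f\in L^1(dL)$ and $f(\varrho)\in L^1(d\varrho)$, integration along chords gives
$$\int_{S^*M}f\,Ha\,dL=\int_{\mathcal H}\big(a(\varrho^-)-a(\varrho^+)\big)f(\varrho)\,d\varrho .\tag{2.2}$$

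### 2.2. Reduction to averages

Let $\lambda\to\infty$ along a sequence, let $J=J(\lambda)\subset I(\lambda)$ be arbitrary, and write $\mathbb E=Z^{-1}\sum_{j\in J}$. The next theorem makes no assumption on the dynamics.

**Theorem 3.** *Let $A$ be a boundary observable. Along a subsequence, there is a $\Phi^t$-invariant $f\in L^1(S^*M)$ such that $\mathbb E1\to\int f\,dL$ and, for all $a\in C_c^\infty(T^*\widetilde M)$,*
$$\mathbb E\langle\operatorname{Op}_{h_j}(a)w_j,w_j\rangle\to\int af\,dL,\qquad \mathbb E\langle A_{h_j}b_j,b_j\rangle\to\int_{\mathcal H}\operatorname{sym}(A)\,p\,f\,d\varrho .$$

*Proof of Theorem 1.* Let $D_j$ be the difference inside the absolute value in (1.1) or (1.2). If the flow is ergodic, $f$ is the constant $\lim\mathbb E1/L(S^*M)$. Hence $\mathbb ED_j\to0$ for every choice of the sets $J$. Apply this to the four sets on which $\pm\operatorname{Re}D_j>0$ or $\pm\operatorname{Im}D_j>0$. ∎

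### 2.3. Semiclassical measures

We use the standard semiclassical calculus [Zw]. The following form of Bessel's inequality allows the test operator to depend on $j$.

**Lemma 2.1.** *Suppose that $\mathbb E|\langle u_j,v\rangle|^2\le B\|v\|^2$ for all $v$ in a Hilbert space. Let $T(r)$ be a $C^1$ family of Hilbert–Schmidt operators on a fixed compact interval containing the numbers $r_j$. Then*
$$\mathbb E\|T(r_j)u_j\|^2\le CB\int\big(\|T(r)\|_{HS}^2+\|T'(r)\|^2_{HS}\big)dr .$$

*Proof.* For a fixed operator, $\mathbb E\|Tu_j\|^2\le B\|T\|^2_{HS}$. Combine this with the one-dimensional Sobolev inequality for $r\mapsto T(r)u_j$. ∎

Unless stated otherwise, we take $r_j=\lambda_j/\lambda$. Then $\partial_r$ is comparable to $h\partial_h$. For each boundary condition we shall prove
$$\mathbb E1\le C,\qquad\mathbb E\|b_j\|^2\le C,\qquad\mathbb E|\langle b_j,v\rangle|^2\le C\lambda^{1-d}\|v\|^2_{L^2(\Gamma)}.\tag{2.3}$$
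After extraction, $\mathbb E1\to m$, and $\mathbb E\langle\operatorname{Op}_{h_j}(a)w_j,w_j\rangle\to\int a\,d\mu$ for a positive measure $\mu$. Over $M$, this measure is supported in $\{|\xi|=1\}$ and satisfies $H\mu=0$. In each chart, the $b_j$ similarly have an averaged semiclassical measure $\nu_0$ relative to $L^2(dx')$.

Let $a\in C_c^\infty$, let $\theta$ be bounded, and let $T_h$ be one of $\operatorname{Op}_h(a)\theta$, $\operatorname{Op}_h(a)^*\theta$ and $\theta\operatorname{Op}_h(a)$. The Hilbert–Schmidt norms of $T_h$ and $h\partial_hT_h$ are at most $C_ah^{(1-d)/2}\|\theta\|_{L^2}$. Hence
$$\mathbb E\|T_{h_j}b_j\|^2\le C_a\|\theta\|^2_{L^2}.\tag{2.4}$$
In particular, the projection of $\nu_0$ to $\Gamma$ is absolutely continuous, and we may put $\nu=\kappa\nu_0$. We call $(b_j)$ *tight* if no mass escapes to infinite frequency, that is, if $\mathbb E\int|\chi b_j|^2dx'\to\int|\chi|^2d\nu_0$ for smooth cutoffs $\chi$.

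**Lemma 2.2.** *For $A_h=\theta_1\operatorname{Op}_h(a)\theta_2$ with $a\in C_c^\infty$, we have $\mathbb E\langle A_{h_j}b_j,b_j\rangle_{L^2(\Gamma)}\to\int\operatorname{sym}(A)\,d\nu$. If $(b_j)$ is tight, this holds for all observables in the chart.*

*Proof.* Approximate $\theta_2$ and $\theta_1\kappa$ in $L^2$ by uniformly bounded smooth functions. For $a\in C_c^\infty$, the errors are controlled by (2.4).

In the tight case, $b_j$ is approximated in mean square by $\operatorname{Op}_{h_j}(q)b_j$ with $q\in C_c^\infty$. So (2.4) again permits the replacement. The result for smooth multipliers is then standard. ∎

To prove Theorem 3, it remains to establish (2.3) and the following statement:
$$\mu=f\,dL,\quad\int f\,dL=m,\quad(b_j)\text{ is tight},\quad \nu=1_{\mathcal H}\,pf^+d\varrho=1_{\mathcal H}\,pf^-d\varrho .\tag{2.5}$$
The last equality contains the invariance of $f$ under reflection.

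## 3. THE DIRICHLET CASE

In this section $h=1/\lambda$. Since $h_j/h\to1$ uniformly on $I(\lambda)$, we may use $h$ to define $\mu$ and $\nu$.

### 3.1. A priori estimates

We need the Rellich–Nečas inequality [Ne], and recall its proof.

**Lemma 3.1.** *Let $X=-\chi^2\partial_d$, with $\chi$ a real cutoff in a chart. If $u\in H^1_0(M)$ and $\Delta u\in L^2(M)$, then $\partial_nu\in L^2(\Gamma)$ and*
$$\int_\Gamma(-X\cdot n)|\partial_nu|^2d\sigma\le\int_M\Big(2\operatorname{Re}(\Delta u\,X\bar u)+2\operatorname{Re}\,g(\nabla_{\nabla u}X,\nabla\bar u)-\operatorname{div}X\,|\nabla u|^2\Big).\tag{3.1}$$

*Proof.* Define $M_l\subset M$ by raising the graph inside the chart to graphs $\varphi_l$ that are smooth near $\operatorname{supp}\chi$. We arrange that $\varphi_l\to\varphi$ uniformly, and that $\nabla\varphi_l\to\nabla\varphi$ boundedly almost everywhere. The solutions $u_l\in H_0^1(M_l)$ of $\Delta u_l=\Delta u$ converge to $u$ in $H^1$.

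For $u_l$, the divergence theorem gives (3.1) with equality. The boundary weight is $\chi^2\sqrt{\det g}\,dx'$. Thus $\chi\partial_nu_l$ is bounded in $L^2(dx')$, and by Green's formula it converges weakly to $\chi\partial_nu$. Conclude by lower semicontinuity. ∎

If $u$ lies in the span of the $e_j$ with $j\in I(\lambda)$, then $\|\Delta u+\lambda^2u\|\le C\lambda\|u\|$. Also $2\operatorname{Re}\int uX\bar u=-\int\operatorname{div}X|u|^2$. So (3.1) gives $\|\partial_nu\|\le C\lambda\|u\|$. By duality,
$$\|b_j\|\le C,\qquad\sum_{j\in I(\lambda)}|\langle b_j,v\rangle|^2\le C\|v\|^2.\tag{3.2}$$

Let $(\tilde e_l,\tilde\lambda_l^2)$ be the eigenpairs of $\widetilde M$, and let $\Pi_\Lambda$ be the spectral projector onto $|\tilde\lambda_l-\lambda|\le\Lambda$. We use Hörmander's bound [Hö] and its standard microlocal form (see [DG]). For fixed $\Lambda\ge2$ and $a\in C_c^\infty$, they read
$$\sum_{s\le\tilde\lambda_l\le s+1}|\tilde e_l(x)|^2\le C(1+s)^{d-1},\qquad\limsup_{\lambda\to\infty}\lambda^{1-d}\|\operatorname{Op}_h(a)\Pi_\Lambda\|_{HS}^2\le C\Lambda\int|a|^2dL.\tag{3.3}$$

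**Proposition 3.2.** *We have $\#I(\lambda)\le C\lambda^{d-1}$. For some $C_0,c>0$ and all large $\lambda$, the interval $[\lambda-C_0,\lambda+C_0]$ contains at least $c\lambda^{d-1}$ of the $\lambda_j$. Moreover, $\mu=f\,dL$ with $\int f\,dL=m$.*

*Proof.* On $\widetilde M$ we have
$$(\Delta+\lambda_j^2)w_j=\lambda_jb_j\delta_\Gamma .\tag{3.4}$$
Hence $(\lambda_j^2-\tilde\lambda_l^2)\langle w_j,\tilde e_l\rangle=\lambda_j\langle b_j,\tilde e_l\rangle_\Gamma$. When $|\tilde\lambda_l-\lambda|>2$, (3.2) yields
$$\sum_{j\in I(\lambda)}|\langle w_j,\tilde e_l\rangle|^2\le C|\tilde\lambda_l-\lambda|^{-2}\|\tilde e_l\|^2_{L^2(\Gamma)}.$$
Sum this over $|\tilde\lambda_l-\lambda|>\Lambda$ and $\tilde\lambda_l\le R\lambda$, using (3.3). For $\tilde\lambda_l>R\lambda$, use $\|\nabla w_j\|=\lambda_j$. The result is
$$\sum_{j\in I(\lambda)}\|(1-\Pi_\Lambda)w_j\|^2\le\frac{C\lambda^{d-1}}\Lambda+C_R\lambda^{d-2}+\frac2{R^2}\#I(\lambda).\tag{3.5}$$
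Since $\sum_j\|\Pi_\Lambda w_j\|^2\le\operatorname{rank}\Pi_\Lambda$, the choice $\Lambda=R=2$ proves the upper bound.

Letting $\lambda$ and then $R$ tend to infinity in (3.5), we get $\limsup\mathbb E\|(1-\Pi_\Lambda)w_j\|^2\le C/\Lambda$. Thus $\mu$ has mass $m$ and is carried by $S^*\widetilde M$. By (3.3) and Bessel's inequality,
$$\int|a|^2d\mu\le C\Lambda\int|a|^2dL+C\Lambda^{-1}\sup|a|^2$$
for every $\Lambda\ge2$. Hence $\mu\ll L$.

For the lower bound, take an even Schwartz function $\alpha\ge0$, not identically zero, whose Fourier transform has small support. By finite speed of propagation, $\sum_j\big(\alpha(\lambda-\lambda_j)+\alpha(\lambda+\lambda_j)\big)|e_j(x)|^2$ agrees on a fixed ball in $M$ with the corresponding sum for $\widetilde M$. By the local Weyl law, that sum is at least $c\lambda^{d-1}$. Integrate over the ball, and use the upper bound to discard the terms with $|\lambda_j-\lambda|>C_0$. ∎

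This proves (2.3). It also follows from (3.2) that $\mathbb E\|\operatorname{Op}_h(a)b_j\|^2\le C\|a\|^2_{L^2}$. So $\nu$ has a bounded density, which we denote by $\nu(\varrho)$.

### 3.2. From the boundary to the interior

Put $P=-h^2\Delta-1$ and $U(t)=e^{-itP/2h}$ on $\widetilde M$.

**Lemma 3.3.** *Let $\mathcal W$ be a compact set of nonzero covectors over a chart. Let $\mathcal C\subset\mathbb R^d$ be a closed cone containing none of the vectors $\pm\xi^\sharp$, $(x,\xi)\in\mathcal W$. There is $\varepsilon>0$ with the following property.*

*Let $B_t$ be a smooth family of semiclassical pseudodifferential operators, microsupported in $\mathcal W$ and zero for $|t|\ge\varepsilon$. Let $c$ be the principal symbol of $B_0$. For $y-z\in\mathcal C$, the kernel $N$ of $h^{-1}\int B_tU(t)\,dt$ satisfies*
$$|N(y,z)|\le Ch^{-d}(1+|y-z|/h)^{-d},$$
*and, uniformly for bounded $|y-z|/h$,*
$$h^dN(y,z)=(2\pi)^{1-d}\int_{S_y^*}c(y,\xi)e^{i\xi\cdot(y-z)/h}d\omega+o(1).$$

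*Proof.* By the short time parametrix, the kernel of $B_tU(t)$ is, modulo $O(h^\infty)$,
$$(2\pi h)^{-d}\int e^{i(S(t,y,\xi)-z\cdot\xi)/h}c(t,y,\xi;h)\,d\xi,\qquad S=y\cdot\xi-\tfrac t2(|\xi|_{g(y)}^2-1)+O(t^2).$$
The amplitude is supported near $\mathcal W$. The $\xi$-gradient of the phase is $y-z-t\xi^\sharp+O(t^2)$, whose length is at least a constant times $|y-z|+|t|$. The higher $\xi$-derivatives are $O(|t|)$.

Integration by parts bounds the kernel by $C_lh^{-d}(1+(|y-z|+|t|)/h)^{-l}$ for every $l$. This gives the first claim. For the second, put $t=hs$ and use dominated convergence, together with $\int e^{-is(|\xi|^2-1)/2}ds=2\pi\,d\omega$. ∎

**Proposition 3.4.** *For almost every $\varrho\in\mathcal H$, we have $\nu(\varrho)=4\gamma f^+(\varrho)=4\gamma f^-(\varrho)$.*

*Proof.* We treat $f^+$. Reversing time gives $f^-$.

*Step 1: choice of a ray.* Almost all of $\Gamma$ in the chart is covered by countably many compact sets $E$, on each of which $\varphi$ and $\nabla\varphi$ agree with a $C^1$ function and its gradient [Fe, 3.1.16]. For such a set $E$ and an interval $T$ with rational endpoints, put
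$$F_{E,T}(\rho)=\sum\frac{\nu(\varrho)}{4\gamma(\varrho)},\qquad\text{summed over }(t,\varrho)\in T\times\mathcal H|_E\text{ with }G^t\varrho^+=\rho .$$
By the area formula, $F_{E,T}\in L^1(S^*\widetilde M)$.

For almost every $\varrho_0=(x_0,\eta_0)$ and almost every $t_0\in(0,\tau(\varrho_0))$, the following hold:

- $x_0$ is a density point of some $E$, and $\Gamma$ is differentiable there.
- $\rho_0=G^{t_0}\varrho_0^+$ is a Lebesgue point of $f$ and of all the $F_{E,T}$.
- $f(\rho_0)=f^+(\varrho_0)$.

Fix such data. Choose a small neighbourhood $\mathcal W$ of $\varrho_0^+$ and a thin cone $\mathcal C$ around $T_{x_0}\Gamma$. Differences of points of $E$ near $x_0$ lie in $\mathcal C$. Take $T\ni t_0$ shorter than the $\varepsilon$ of Lemma 3.3, and so short that $G^{-t}\rho_0$ stays in the interior of $\mathcal W$ for $t\in\overline T$. Shrinking $T$ further, $F=F_{E,T}$ satisfies $F(\rho_0)=\nu(\varrho_0)/4\gamma(\varrho_0)$.

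Let $0\le a_r\le1$ be smooth, supported in the ball $B(\rho_0,r)\subset T^*\widetilde M$, and equal to $1$ on $B(\rho_0,r/2)$. Then $\int a_r^2dL\asymp r^{2d-1}$. We let $h\to0$ first, and $r\to0$ afterwards.

*Step 2: Duhamel's formula.* Put $s_j=(h^2\lambda_j^2-1)/2h\in[0,2]$. By (3.4),
$$\frac d{dt}e^{its_j}U(t)w_j=\frac i2h\lambda_j\,e^{its_j}U(t)(b_j\delta_\Gamma).$$
Choose $t_1$ slightly larger than $t_0$. The curve $G^{-t}\rho_0$, $0\le t\le t_1$, lies over $\Gamma$ only at $t=t_0$, and it ends outside $\overline M$. Let $\alpha\in C_c^\infty(T)$ be real and equal to $1$ near $t_0$. For small $r$, Egorov's theorem on $\widetilde M$ gives
$$\operatorname{Op}_h(a_r)w_j=-\frac i2h\lambda_j\,\mathcal R(s_j)b_j+O(h^\infty),\tag{3.6}$$
where
$$\mathcal R(s)v=\operatorname{Op}_h(a_r)\int\alpha(t)e^{its}U(t)(v\delta_\Gamma)\,dt .$$

The kernel of $\mathcal R(s)^*\mathcal R(s)$ is the restriction of $hN$ to $\Gamma\times\Gamma$, where $N$ is as in Lemma 3.3 with
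$$B_t=e^{its}\int\alpha(t')\alpha(t'+t)\,U(-t')\operatorname{Op}_h(a_r)^*\operatorname{Op}_h(a_r)U(t')\,dt'.$$
It is negligible unless both points are near $x_0$, and all estimates are uniform for $s\in[0,2]$.

By differentiability and transversality, the base point of $G^{-t}\rho_0$ is at distance $\gtrsim|t-t_0|$ from $\Gamma$ for $t\in T$. Consequently, over $\Gamma$ and for small $r$, the principal symbol of $B_0$ is $c=\int_Ta_r^2\circ G^t\,dt$. It is at most $Cr$, and it is supported within distance $Cr$ of $\varrho_0^+$.

*Step 3: the contribution of $\Gamma\setminus E$.* Apply Lemma 2.1 with parameter $s$. The Hilbert–Schmidt norms are integrals of the kernel on the diagonal. The derivative $\mathcal R'(s)$ has the same form as $\mathcal R(s)$, with $\alpha$ replaced by $it\alpha$. Lemma 3.3 therefore gives
$$\limsup_{h\to0}\mathbb E\|\mathcal R(s_j)1_{\Gamma\setminus E}b_j\|^2\le C\int_{\Gamma\setminus E}\int_{S^*_y}c\,d\omega\,d\sigma\le Cr^d\sigma\big(B(x_0,Cr)\setminus E\big)=o(r^{2d-1}).\tag{3.7}$$

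*Step 4: the contribution of $E$.* For $y,z\in E$ and $\eta=\xi|_{T_y\Gamma}$, we have uniformly
$$\xi\cdot(y-z)=\eta\cdot(y'-z')+o(|y'-z'|).$$
In coordinates, $d\omega=(\gamma\kappa)^{-1}d\eta$, and $\kappa$ is continuous on $E$. Lemma 3.3 and Schur's test thus give, in operator norm,
$$1_E\mathcal R(s)^*\mathcal R(s)1_E=1_E\operatorname{Op}_h(\tilde c)1_E+o(1),\qquad\tilde c(\varrho)=c(\varrho^+)/\gamma .$$
Here $\tilde c$ is computed on the $C^1$ graph. It is continuous in $x'$ with values in $C_c^\infty(\mathbb R^{d-1}_\eta)$. So $\operatorname{Op}_h(\tilde c)$ is a norm limit, uniformly in $h$, of operators with smooth symbols. Lemma 2.2 now yields
$$\mathbb E\|\mathcal R(s_j)1_Eb_j\|^2\to\int_{\mathcal H|_E}\tilde c\,d\nu=4\int a_r^2F\,dL.\tag{3.8}$$

Combining (3.6)–(3.8), we obtain
$$\Big|\Big(\int a_r^2f\,dL\Big)^{1/2}-\Big(\int a_r^2F\,dL\Big)^{1/2}\Big|=o(r^{(2d-1)/2}).$$
Since $\rho_0$ is a Lebesgue point, $f(\rho_0)=F(\rho_0)$. ∎

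Thus $f$ is invariant, and $f(\varrho)=\nu(\varrho)/4\gamma$ is integrable. It remains to exclude boundary mass outside $\mathcal H$ and at infinite frequency.

The gradients $h_j\nabla w_j$ have matrix semiclassical measure $\xi\otimes\xi\,\mu$. They lose no mass, since $\mathbb E\|h_j\nabla w_j\|^2\to m=\int|\xi|^2d\mu$. Apply (3.1) to $e_j$, divide by $\lambda_j^2$, and average. The terms containing $\operatorname{div}X$ cancel in the limit. Since $g(\nabla_\xi X,\xi)=H(\xi\cdot X)$, formula (2.2) gives
$$\limsup\mathbb E\int_\Gamma(-X\cdot n)|b_j|^2d\sigma\le2\int H(\xi\cdot X)f\,dL=\int_{\mathcal H}(-X\cdot n)\,4\gamma f\,d\varrho=\int_{\mathcal H}(-X\cdot n)\,d\nu .$$
The weight $(-X\cdot n)\kappa=\chi^2\sqrt{\det g}$ is continuous, and positive where $\chi\ne0$. So $\mathcal H$ accounts for all the mass, $(b_j)$ is tight, and (2.5) is proved.

## 4. ROBIN AND NEUMANN CONDITIONS

### 4.1. A priori estimates

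The trace inequality $\|u\|^2_{L^2(\Gamma)}\le C\|u\|\|u\|_{H^1}$ shows that the quadratic form is at least $\frac12\|\nabla u\|^2-C\|u\|^2$. By min-max and the Neumann Weyl bound, $\#I(\lambda)\le C\lambda^d$. On the span of the $e_j$ with $j\in I(\lambda)$, the same inequality gives $\|u\|^2_{L^2(\Gamma)}\le C\lambda\|u\|^2$. This proves the first and third bounds in (2.3).

**Lemma 4.1.** *Let $\zeta=e^{-\lambda\operatorname{dist}(\cdot,\Gamma)}$. Then*
$$\mathbb E\big(\|\zeta e_j\|^2+\lambda^{-2}\|\nabla(\zeta e_j)\|^2\big)\le C/\lambda .$$

*Proof.* Test the equation against $\zeta^2e_j$. Since $\zeta=1$ on $\Gamma$,
$$\|\nabla(\zeta e_j)\|^2+\langle Kb_j,b_j\rangle=\int_M(\lambda_j^2\zeta^2+|\nabla\zeta|^2)|e_j|^2 .$$
Hence $\|\zeta e_j\|_{H^1}\le C\lambda\|\zeta e_j\|$.

Let $\mathcal A_\delta u(z)$ be the mean of $u$ over $B(z,\delta)\cap M$. The extension theorem gives $\|u-\mathcal A_\delta u\|\le C\delta\|u\|_{H^1}$. Taking $\delta$ to be a small multiple of $1/\lambda$, we obtain $\|\zeta e_j\|\le2\|\mathcal A_\delta(\zeta e_j)\|$. By Bessel's inequality,
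$$\sum_j|\mathcal A_\delta(\zeta e_j)(z)|^2\le C\lambda^d\zeta(z)^2 .$$
Finally, $\int_M\zeta^2\le C/\lambda$. ∎

By the trace theorem, $(b_j)$ is bounded in mean square in the semiclassical space $H^{1/2}_{1/\lambda}(\Gamma)$. This completes (2.3) and proves tightness.

The functions $(1-\zeta)w_j$ are bounded in $H^1_{1/\lambda}(\widetilde M)$, and $\mathbb E\|\zeta w_j\|^2\to0$. So $\mu$ has mass $m$. Orthonormality gives $\mathbb E|\langle w_j,v\rangle|^2\le\lambda^{-d}\|v\|^2$, and Lemma 2.1 then yields
$$\int|a|^2d\mu\le C\int\big(|a|^2+|\xi\cdot\partial_\xi a|^2\big)dx\,d\xi .$$
Applying this to products $\chi(x)q(\xi)$ shows that $\mu$ does not charge $\Gamma$. Hence it is carried by $S^*M$. Applying it to symbols that are homogeneous near $|\xi|=1$ shows that $\mu=f\,dL$.

### 4.2. Rescaling at almost every boundary point

Write $\nu=\nu_x(d\eta)\,d\sigma(x)$. For almost every $x\in\Gamma$, decompose $Y\in T_x\widetilde M$ as $y+tn$, with $y\in T_x\Gamma$. The Laplacian $\Delta_x$, integrals and Fourier transforms on these spaces refer to the metric $g(x)$. Define sequences indexed by $j$:
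$$\mathbf w(\psi)_j=h_j^{-d}\langle w_j,\psi_{x,h_j}\rangle_{L^2(\widetilde M)},\qquad\mathbf b(\vartheta)_j=h_j^{1-d}\langle b_j,\vartheta_{x,h_j}\rangle_{L^2(\Gamma)}.$$
Put $\|\psi\|_*=\|\psi\|_{L^2}+\|Y\cdot\nabla\psi\|_{L^2}$, and similarly for $\vartheta$. By Lemma 2.1, uniformly in $x$,
$$\mathbb E|\mathbf w(\psi)|^2\le C\|\psi\|_*^2,\qquad\mathbb E|\mathbf b(\vartheta)|^2\le C\|\vartheta\|^2_*.\tag{4.1}$$

By separability, we may assume that $\mathbb E\,\mathbf w(\psi_1)\overline{\mathbf w(\psi_2)}$ converges weak-$*$ in $L^\infty(d\sigma)$ to $Q_x(\psi_1,\psi_2)$. For almost every $x$, $Q_x$ is a nonnegative form bounded in $\|\cdot\|_*$.

At Lebesgue points of $\kappa$, Lemma 2.1 allows us to freeze $\kappa$. This replaces $\mathbf b(\vartheta)_j$ by $\big(\overline{\hat\vartheta}(h_jD)b_j\big)(x')$. Hence $\mathbb E|\mathbf b(\vartheta)|^2$ converges weak-$*$ to $\int|\hat\vartheta|^2d\nu_x$. By (4.1) and approximation by simple functions, both limits remain valid for the bounded, measurably $x$-dependent families of test functions used below.

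Let $u_\eta$ solve
$$u''+(1-|\eta|^2)u=0,\qquad u(0)=1,\qquad u'(0)=k(x,\eta),$$
and put $\mathcal U_\eta(Y)=e^{i\eta\cdot y}u_\eta(t)1_{t>0}$.

**Proposition 4.2.** *The measure $\nu$ is carried by $\mathcal H$, and $\tilde\nu=\frac{\gamma^2+k^2}{4\gamma}\nu$ is finite. For almost every $x$ and all Schwartz functions $\psi_1,\psi_2$,*
$$Q_x(\psi_1,\psi_2)=\int\langle\mathcal U_\eta,\psi_1\rangle\overline{\langle\mathcal U_\eta,\psi_2\rangle}\,d\nu_x(\eta).\tag{4.2}$$

*Proof.* Fix a point $x$ where $\Gamma$ is differentiable, which is a Lebesgue point of $n$, and where (2.1) holds. For $v\in C_c^\infty$ and $h=h_j$, Green's formula reads
$$\langle w_j,(h^2\Delta+1)v_{x,h}\rangle=h\langle b_j,(hK-h\partial_n)v_{x,h}\rangle_\Gamma .$$
Put $\ell v=(k(x,D)-\partial_t)v|_{t=0}$. The two test functions in this formula differ from $((\Delta_x+1)v)_{x,h}$ and $(\ell v)_{x,h}$ by errors whose $L^2$ norms are $o(h^{d/2})$ and $o(h^{(d-1)/2})$ respectively.

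The same bounds hold after applying $h\partial_h$. For the boundary error this follows from homogeneity: its $h\partial_h$ derivative is the corresponding error for $v-Y\cdot\nabla v$. Lemma 2.1 therefore gives
$$\mathbb E\big|\mathbf w((\Delta_x+1)v)-\mathbf b(\ell v)\big|^2\to0.\tag{4.3}$$
By (4.1), this extends to Schwartz functions $v$. Similarly, $\mathbb E|\mathbf w(\psi)|^2\to0$ if $\psi$ is a Schwartz function supported in $\{t\le0\}$.

Suppose now that the tangential Fourier transform $\hat\psi(\eta,t)$ is in $C_c^\infty$. Solve $\hat v''+(1-|\eta|^2)\hat v=\hat\psi$ with $\hat v=0$ for large $t$, and cut off $v$ in the region $t<-1$. Then $v$ is a Schwartz function, and $(\Delta_x+1)v=\psi$ for $t>-1$. Two integrations by parts give
$$\widehat{\ell v}(\eta)=\int_0^\infty u_\eta(t)\hat\psi(\eta,t)\,dt=\overline{\langle\mathcal U_\eta,\psi\rangle}.$$
Taking weak limits in (4.3), first for a countable dense family, proves (4.2) for all such $\psi$.

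Take $\psi=\vartheta(y)\,\delta\alpha(\delta t)$ with $0<\delta\le1$. Here $\alpha\ge0$ is supported in $[\frac12,1]$ and has integral one, and $\hat\vartheta\in C_c^\infty$ equals $1$ for $|\eta|\le R$. Then $\|\psi\|_*^2\le C_R\delta$. If $|\eta|^2\ge1-\delta^2$ and $0\le t\le1/\delta$, then $u_\eta(t)\ge\frac12(1+kt)$. So (4.1) and (4.2) imply
$$\int_{1-\delta^2\le|\eta|^2\le R^2}(1+k/\delta)^2\,d\nu_x\le C_R\delta .$$
Letting $\delta\to0$ shows that $\nu_x$ is carried by $\{|\eta|<1\}$. Summing over the shells $\delta/2<\gamma\le\delta$, with $\delta=2^{-l}$, shows that $\tilde\nu$ is finite.

Finally, $|u_\eta(t)|\le1+Ct$ on $\mathcal H$. Hence (4.2) extends to all Schwartz functions by continuity. ∎

### 4.3. The law of reflection

**Proposition 4.3.** *For every smooth function $a$ on $S^*\widetilde M$ supported over the chart,*
$$\int f\,Ha\,dL=\int_{\mathcal H}\big(a(\varrho^-)-a(\varrho^+)\big)d\tilde\nu .\tag{4.4}$$

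*Proof.* Let $\psi\in C_c^\infty(\mathbb R^d)$, and let $\chi$ be a real cutoff in the chart. Define $\Psi w(z)=h^{-d}\langle w,\psi_{z,h}\rangle$. This is a semiclassical pseudodifferential operator with principal symbol $q(z,\xi)=\int_{T_z\widetilde M}e^{i\xi\cdot Y}\overline{\psi(Y)}\,dY$.

Take $h=h_j$, $P=-h^2\Delta-1$ and $a=\chi|q|^2$. The commutator formula for $[\Psi^*\chi\Psi,P]$ on $\widetilde M$ gives
$$\mathbb E\,h_j^{-1}\operatorname{Im}\langle\chi\Psi Pw_j,\Psi w_j\rangle\to\int Ha\,d\mu.\tag{4.5}$$

Since $Pw_j$ is supported on $\Gamma$, only points $z=x+h_js\partial_d$ with $x\in\Gamma$ and $|s|\le s_0$ contribute. With $\psi_s=\psi(\cdot-s\partial_d)$, we have
$$\Psi w_j(z)=\mathbf w(\psi_s)_j,\qquad\Psi Pw_j(z)=-\mathbf w((\Delta_x+1)\psi_s)_j+\text{error}.$$
The error is $O(h_j)$ times the root mean square of $w_j$ over a ball of radius $Ch_j$ around $x$. Its contribution to (4.5) is at most $C\,\mathbb E\|\zeta e_j\|^2$, which tends to zero. Since $dz=h_j\,dx'ds$, the limit (4.5) equals
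$$-\int\chi(x)\int_{-s_0}^{s_0}\operatorname{Im}Q_x\big((\Delta_x+1)\psi_s,\psi_s\big)\sqrt{\det g(x)}\,ds\,dx'.$$

Insert (4.2), and write $\langle\mathcal U_\eta,\psi(\cdot-y-tn)\rangle=e^{i\eta\cdot y}V(t)$. The normal component of $s\partial_d$ is $t=s\,g(\partial_d,n)$, and $\sqrt{\det g}\,ds\,dx'=dt\,d\sigma$. The function $V$ vanishes for $t\ll0$. For $t\gg0$,
$$V(t)=c_+q(\varrho^+)e^{i\gamma t}+c_-q(\varrho^-)e^{-i\gamma t},\qquad c_\pm=\tfrac12(1\mp ik/\gamma).$$
Therefore
$$-\operatorname{Im}\int(V''+\gamma^2V)\overline V\,dt=-\operatorname{Im}(V'\overline V)(+\infty)=\frac{\gamma^2+k^2}{4\gamma}\big(|q(\varrho^-)|^2-|q(\varrho^+)|^2\big).$$
This proves (4.4) for $a=\chi|q|^2$. By polarization, these symbols span a dense subspace in the $C^1$ topology on $S^*\widetilde M$. ∎

By (4.4), $Hf$ is the finite measure $\tilde\nu^+-\tilde\nu^-$, where $\tilde\nu^\pm$ is the image of $\tilde\nu$ under $\varrho\mapsto\varrho^\pm$. The measures $\tilde\nu^+$ and $\tilde\nu^-$ are carried by disjoint sets.

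In a flow box, a directional derivative that is a finite measure equals the integral of the derivatives along the flow lines [AFP, §3.11]. Along almost every geodesic, $f$ is piecewise constant. It jumps by $f^+(\varrho)$ at $\varrho^+$ and by $-f^-(\varrho)$ at $\varrho^-$, and the transverse measure is $d\varrho$. Hence
$$\tilde\nu=f^+d\varrho=f^-d\varrho .$$
This is (2.5). Theorems 3 and 1 are proved.

## 5. SHORT WINDOWS FOR NEUMANN CONDITIONS

For a positive function $R$ on the circle, let $M_R\subset\mathbb R^2$ be the star-shaped domain with radial function $R$. Let $\mathcal P$ be the set of $R$ such that $M_R$ is a polygon, $1<R<2$ and $\|R'\|_\infty<3$. Let $\mathcal L$ be the closure of $\mathcal P$ in $W^{1,1}$. It is a complete metric space of Lipschitz domains. The radial maps between these domains are uniformly bi-Lipschitz.

The first lemma uses the approximation method of Katok and Zemlyakov, as described in [Tr].

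**Lemma 5.1.** *The billiard flow is ergodic for a residual set of $R\in\mathcal L$.*

*Proof.* Let $u$ range over a countable dense subset of $C_c(\mathbb R^2\times S^1)$, and let $\bar u$ be its mean over $S^*M_R$. Put
$$V(R,u,T)=\int_{S^*M_R}\Big|\frac1T\int_0^Tu\circ\Phi^t\,dt-\bar u\Big|\,dL .$$
Ergodicity is equivalent to $\inf_TV(R,u,T)=0$ for all $u$. By [KMS], polygons with ergodic flow are dense among polygons with any given number of sides, hence dense in $\mathcal L$. It therefore suffices to prove that $V(\cdot,u,T)$ is continuous at every $R\in\mathcal P$. Each set $\{\inf_TV<1/l\}$ then has dense interior.

Let $R_l\to R\in\mathcal P$. The boundaries converge uniformly, and the normals converge in measure as functions of the polar angle. Choose $\varepsilon_l\to0$ so that the set $\Sigma_l\subset\partial M_{R_l}$ where the normals differ by more than $\varepsilon_l$ has length tending to zero. The trajectories that meet $\Sigma_l$ before time $T$ have measure at most $2T|\Sigma_l|$. After passing to a subsequence, almost every initial condition avoids $\Sigma_l$ for large $l$, and its trajectory in the polygon avoids the vertices.

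For such an initial condition, the trajectories converge, by induction on the reflections. Near each reflection of the limiting trajectory, the approximating one reflects in a nearly correct normal. It cannot reflect again nearby, since its velocity then has positive scalar product with every nearby normal outside $\Sigma_l$. Dominated convergence finishes the proof. ∎

**Lemma 5.2.** *For every $N$, the following set has dense interior in $\mathcal L$: the set of $R$ for which some $\lambda>N$ satisfies*
$$\sum_{|\lambda_j-\lambda|\le W(\lambda)}\|b_j\|^2\ge N\big(\lambda W(\lambda)+\lambda^{4/3}\big).\tag{5.1}$$

*Proof.* We construct surface waves with zero group velocity along a sawtooth.

*Step 1: a surface wave.* Let $\mathcal S=\{(X,Y):Y>\operatorname{dist}(X,2\mathbb Z)\}$, with cell $\mathcal S_0=\{0<X<1,\ Y>X\}$. On $\mathcal S_0$, impose the Dirichlet condition on $X=1$ and the Neumann condition elsewhere. The essential spectrum begins at $\pi^2/4$.

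Following the variational method of [ELV], test with $u=\cos(\pi X/2)e^{-\delta Y}$. As $\delta\to0$,
$$\int_{\mathcal S_0}\Big(|\nabla u|^2-\frac{\pi^2}4u^2\Big)\to\frac{\pi^2}4\int_0^1X\cos\pi X\,dX=-\frac12 .$$
So there is a ground state $u_0$, with eigenvalue $k_0^2\in(0,\pi^2/4)$. It decays exponentially. By unique continuation, its trace on the slanted side is nonzero.

Write $\mathfrak a(u,\phi)=\int(\nabla u\cdot\nabla\phi-k_0^2u\phi)$. Functions on $\mathcal S_0$ that vanish on $X=0$ satisfy $\int|\partial_Xu|^2\ge\frac{\pi^2}4\int|u|^2$, by integration over horizontal segments. Thus $\mathfrak a$ is coercive on their subspace of $H^1$. There is a function $u_1$ in that subspace such that
$$\mathfrak a(u_1,\phi)=\int(\phi\,\partial_Xu_0-u_0\,\partial_X\phi)\tag{5.2}$$
for every $\phi$ in it. Coercivity persists with a small exponential weight, so $u_1$ also decays exponentially.

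Extend $u_0$ evenly across the lines $X\in2\mathbb Z$ and oddly across the lines $X\in2\mathbb Z+1$. Extend $u_1$ with the opposite parities. Then $\mathfrak a(u_0,\phi)=0$ and (5.2) hold on $\mathcal S$, for all $\phi\in H^1(\mathcal S)$ with bounded support.

*Step 2: quasimodes.* Let $\chi(X)=\chi_1(X/\ell)$, with $\chi_1$ a fixed bump function and $\ell$ large. In the expansion of $\mathfrak a(\chi u_0+\chi'u_1,\phi)$, the terms containing $\chi'$ cancel by (5.2). What remains is
$$\int\chi''\big(u_1\partial_X\phi-\phi\,\partial_Xu_1-u_0\phi\big).$$
Cutting off at height $Y\sim\ell$ adds an exponentially small error. After normalization, we obtain a function $v$ supported in a box of size $C\ell$, with
$$\|v\|=1,\qquad\|v\|_{L^2(\partial\mathcal S)}\ge c,\qquad|\mathfrak a(v,\phi)|\le C\ell^{-2}\|\phi\|_{H^1}.$$

*Step 3: insertion in a polygon.* Take any polygon of $\mathcal P$. Cut off a vertex farthest from the origin by a segment of small length $s$, perpendicular to the radius. Replace most of this segment by a piece of the sawtooth scaled by $k_0/\lambda$. For small $s$ and large $\lambda$, the new polygon belongs to $\mathcal P$ and is close to the original one in $W^{1,1}$.

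Write $W=W(\lambda)$, and choose $\ell=C_1(\lambda/W)^{1/2}$. Then $\ell\to\infty$ and $\ell/\lambda\to0$. The sawtooth carries at least $cs\lambda/\ell$ disjointly supported rescaled copies of $v$. With $\|\phi\|_\lambda^2=\|\phi\|^2+\lambda^{-2}\|\nabla\phi\|^2$, each normalized copy satisfies
$$\|v\|=1,\qquad\|v\|^2_{L^2(\Gamma)}\ge c\lambda,\qquad\Big|\int\big(\lambda^{-2}\nabla v\cdot\nabla\phi-v\phi\big)\Big|\le C\ell^{-2}\|\phi\|_\lambda .\tag{5.3}$$

Transport these functions by the radial map to $M_R$, for $R$ near the new polygon. As $R$ approaches it, the differential of this map tends to the identity, boundedly and in measure. Hence, after renormalization, (5.3) persists on a neighbourhood in $\mathcal L$. The neighbourhood depends on $\lambda$, but the constants change only by fixed factors.

*Step 4: spectral projection.* Let $\Pi$ be the Neumann spectral projector of $M_R$ onto $|\lambda_j-\lambda|\le W$. The spectral theorem and (5.3) give
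$$\|(1-\Pi)v\|_\lambda\le C\ell^{-2}\lambda/W=CC_1^{-2}.$$
We also have $\|u\|^2_{L^2(\Gamma)}\le C\lambda\|u\|_\lambda^2$, uniformly on $\mathcal L$. So a large fixed $C_1$ ensures that $\|\Pi v\|^2_{L^2(\Gamma)}\ge c\lambda$.

The left side of (5.1) is the squared Hilbert–Schmidt norm of $u\mapsto(\Pi u)|_\Gamma$, and the copies of $v$ are orthonormal. That side is therefore at least $cs\lambda^{3/2}W^{1/2}$. Since $1\le W=o(\lambda)$, this proves (5.1) for large $\lambda$. ∎

*Proof of Theorem 2.* By Baire's theorem, some $M_R$ has ergodic billiard flow and belongs to the set of Lemma 5.2 for every $N$.

Netrusov and Safarov [NS, Corollary 1.6] proved that, on a planar domain of Hölder class $\alpha\in(\frac12,1)$, the Neumann Weyl law holds with remainder $O(\lambda^{1/\alpha})$. Taking $\alpha=3/4$, we obtain
$$\#\{j:|\lambda_j-\lambda|\le W(\lambda)\}\le C\big(\lambda W(\lambda)+\lambda^{4/3}\big).$$
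Together with (5.1), this proves the theorem. ∎
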